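\documentclass[10pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,paralist}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\V}{\mathbb V}
\newcommand{\X}{\mathbb X}\newcommand{\Y}{\mathbb Y}
\newcommand{\M}{\mathcal M}\newcommand{\N}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cC}{\mathcal C}\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}\newcommand{\sS}{\mathscr S}\newcommand{\bL}{\mathbf L}
\newcommand{\Zed}{\mathfrak Z}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\bx}{\mathbf x}\newcommand{\bv}{\mathbf v}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\Diff}{Diff}
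\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ta}{Ta}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Kudla-Rapoport divisors at arbitrary primes and Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the arithmetic degrees of the Kudla-Rapoport cycles indexed by positive definite matrices are Fourier coefficients of the central derivative of an Eisenstein series, for the Shimura variety of an arbitrary Hermitian lattice of signature $(n-1,1)$ over an arbitrary imaginary quadratic field. Nothing is assumed at the ramified primes or at $2$. The Eisenstein series differs from the standard one by finitely many correction terms at the bad primes. The proof is local, and rests on a uniqueness theorem for derivatives of Whittaker functions.
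\end{abstract}
\maketitle

\section{Introduction}

Kudla and Rapoport \cite{KR3} predicted that the intersection numbers of $n$ special divisors on an integral model of a unitary Shimura variety of signature $(n-1,1)$ are Fourier coefficients of the central derivative of an Eisenstein series on $U(n,n)$. Sankaran \cite{Sa} proved an identity of this kind for $n=2$ and polarizations of degree $d^2$, where $d$ is a squarefree product of inert primes. His hypothesis on the Fourier index excludes the cycles lying over ramified primes, and his local calculations are made for $p\ne2$. As in \cite{KR1}, the standard Eisenstein series has to be corrected at the primes of bad reduction.

The underlying local identity has since been proved in every dimension for several families of lattices. At an inert prime, Li and Zhang \cite{LZ} treated self-dual and almost self-dual lattices, and Luo \cite{Lu}, following Cho, He and Zhang \cite{CHZ}, treated all vertex lattices. At Iwahori level, Cho, He, Lee and Zhang \cite{CHLZ} have a conjecture and a proof for $n=2$. At a ramified prime, the exotic smooth models were treated by Li and Liu \cite{LL} and Yao \cite{Ya}, and self-dual lattices by He, Shi and Yang \cite{HSY} for $n=2$ and by He, Li, Shi and Yang \cite{HLSY} in general. All of these results require $p$ to be odd. In particular, the global formula of \cite{HLSY} covers every positive definite index only when $2$ splits in the quadratic field.

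In this paper we remove all restrictions on the field, the prime and the lattice.

To state the result, let $k$ be an imaginary quadratic field, and let $L$ be an integral Hermitian $o_k$-lattice of signature $(n-1,1)$, with dual $L^\sharp$. Let $\M_0$ be the stack over $o_k$ of elliptic curves $E$ with an $o_k$-action of signature $(1,0)$. Let $\M^{\rm nv}$ be the stack of pairs $(E,A)$, where $E\in\M_0$ and $A$ is an abelian scheme of dimension $n$ with an $o_k$-action and a polarization $\lambda_A$ of degree $[L^\sharp:L]$ inducing conjugation on $o_k$. The module $\Hom_{o_k}(E,A)$ carries the Hermitian form
\begin{equation}\label{form}
(x,y)=\lambda_E^{-1}\circ x^\vee\circ\lambda_A\circ y,
\end{equation}
and the same formula applies to $p$-divisible groups and Tate modules.

Consider the open and closed part of the generic fibre of $\M^{\rm nv}$ where $A$ has signature $(n-1,1)$ and $\Hom_{o_k}(\Ta_\ell E,\Ta_\ell A)\simeq L_\ell$ for all $\ell$. There $\Lie A$ contains a unique line on which $o_k$ acts through conjugation. We define $\M=\M_L$ to be the Zariski closure of this part in the bundle of lines in $\Lie A$ over $\M^{\rm nv}$. At unramified primes the line is determined by $A$, and $\M$ is the usual flat model. At ramified primes the line makes the special divisors Cartier. Where the Kr\"amer model is defined, it gives the same intersection numbers as $\M$, see Remark \ref{modelRmk}.

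For a Hermitian matrix $T$ of size $r$, let $\Zed(T)\to\M$ parametrize the tuples $\bx\in\Hom_{o_k}(E,A)^r$ with Gram matrix $(\bx,\bx)=T$. Suppose $T\in\Herm_n(k)$ is positive definite, with diagonal entries $t_1,\dots,t_n$. Then $\Zed(T)$ is open and closed in $\Zed(t_1)\times_\M\dots\times_\M\Zed(t_n)$, and we put
\[
\widehat\deg\,\Zed(T)=\sum_{\mathfrak p\subset o_k}\chi\big(\Zed(T)_{\mathfrak p},\ \cO_{\Zed(t_1)}\otimes^{\mathbb L}\dots\otimes^{\mathbb L}\cO_{\Zed(t_n)}\big)\,\log N(\mathfrak p),
\]
with Euler characteristics weighted by automorphisms in the usual way.

For a local Hermitian lattice $\Lambda$, let $\Phi_\Lambda(s)$ be the Siegel-Weil section of the characteristic function of $\Lambda^n$. Our Eisenstein series $\mathcal E(z,s)$ has genus $n$ and weight $n$, and is normalized in \S\ref{EisSec}. Its finite components have the form
\begin{equation}\label{section}
\Phi_p^*(s)=\Phi_{L_p}(s)+s\sum_{\Lambda'}a_p(\Lambda')\,\Phi_{\Lambda'}(s).
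\end{equation}
Here $\Lambda'$ runs over the isometry classes of lattices in the $n$-dimensional Hermitian space over $k_p$ that is not isometric to $L\otimes\Q_p$. The sum is empty for split $p$.

\begin{maintheorem}
Let $k$ be any imaginary quadratic field, of discriminant $\Delta$, and let $L$ be any integral Hermitian $o_k$-lattice of signature $(n-1,1)$. There are constants $a_p(\Lambda')$, all but finitely many of them zero, and zero unless $p$ divides $2\Delta[L^\sharp:L]$, such that
\[
\widehat\deg\,\Zed(T)\ q^T=\frac{2\,h(k)}{|o_k^\times|}\ \mathcal E_T'(z,0)
\]
for every positive definite $T\in\Herm_n(k)$. Here $h(k)$ is the class number and $q^T=e^{2\pi i\tr(Tz)}$.
\end{maintheorem}

For $n=2$, summing over the genera considered in \cite{Sa} gives the identity of that paper without its hypothesis $|\Diff(T)|\ge1$. The constants $a_p(\Lambda')$ are uniquely determined by a local identity, and Corollary \ref{localCor} expresses each of them through finitely many local intersection numbers and Whittaker derivatives. Unlike the papers cited above, we do not evaluate the constants in closed form. Nor do we treat singular $T$.

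The proof uses no description of the special fibre and no formula for representation densities. We let the Schwartz function vary, and work modulo orbital integrals on the space of special homomorphisms, in the spirit of the arithmetic transfer conjectures \cite{RSZ}. In \S2 we show that intersection numbers then define a linear map on the Schwartz space with certain symmetries, and we find its growth near matrices of corank one. In \S3 we show that derivatives of Whittaker functions have the same symmetries and the same growth, and that these properties determine the map (Theorem \ref{unique}). The main point there is a contraction argument in an $L^2$-model of the degenerate principal series. The global statement follows in \S4 along the lines of \cite{KR3,Sa}.

Several ingredients have precedents. Lemma \ref{obs} adapts the obstruction calculus of \cite{KR2,Ho2}. Linear invariance was proved on regular models by Terstiege \cite{Te} and Howard \cite{Ho2}, and the use of difference divisors comes from \cite{Te}. The local constancy of special divisors on vertical cycles is exploited in \cite{LZ,HLSY}, and degeneration to corank one is central to the work of Chen \cite{Ch}.

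\subsection*{Notation}
Conjugation is written $a\mapsto\bar a$, and $a^*={}^t\bar a$ for a matrix $a$. Hermitian forms are linear in the second variable, so that $(\bx a,\bx a)=a^*(\bx,\bx)a$. We write $\sS(\cdot)$ for locally constant functions of compact support.

\section{Local Kudla-Rapoport cycles at arbitrary level}

In this section and the next, $p$ is any prime and $F/\Q_p$ is any quadratic field extension. Write $O=\Z_p[\zeta]$ for its ring of integers, $\pi$ for a uniformizer, $e$ for the ramification index, and $|a|_F=|a\bar a|$. Let $\breve O$ be the ring of integers of the completed maximal unramified extension $\breve F$ of $F$, and let $\F$ be its residue field.

Fix an integral Hermitian $O$-lattice $\Lambda$ of rank $n\geq1$. Let $V=\Lambda\otimes\Q_p$, and let $\V$ be the other Hermitian space of dimension $n$. Put
\[
G=U(V),\qquad J=U(\V),\qquad M=GL_n(F),\qquad H=\Herm_n(F),
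\]
and fix Haar measures on $G$ and $J$. Let $H_V\subset H$ be the set of Gram matrices of bases of $V$. For $\varphi\in\sS(V^n)$ and $T=(\bv,\bv)\in H_V$, put
\[
\Orb_\varphi(T)=\int_G\varphi(g\bv)\,dg,
\]
and let $\cR(V)$ be the space of these functions. When convenient we extend them by zero. For a lattice $\Lambda'\subset V$, let $N_{\Lambda'}(T)$ be the number of lattices in $V$ that are isometric to $\Lambda'$ and contain $\bv$. The orbital integral of $1_{\Lambda'^n}$ is then $\vol(U(\Lambda'))N_{\Lambda'}$.

A non-degenerate $T^\flat\in\Herm_{n-1}(F)$ is the Gram matrix of some $\bv^\flat\in V^{n-1}$, and the map $g\mapsto g\bv^\flat$ is proper. Hence $\Orb_\varphi(T^\flat\oplus t)$ is constant for small $t$ with $T^\flat\oplus t\in H_V$. We denote this value by $\Orb_\varphi(T^\flat\oplus0)$. All of this notation applies to $\V$ as well.

The group $M$ acts on functions by $(m\varphi)(\bv)=\varphi(\bv m)$ and $(mf)(T)=f(m^*Tm)$. Locally constant functions on $H$ act by multiplication, through the Gram matrix in the case of $\sS(V^n)$.

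\begin{definition}
Let $\cC\supset\cR(\V)$ be the space of functions on $H_\V$ that have bounded support in $H$ and are fixed by an open subgroup of $M$. A linear map $\sS(V^n)\to\cC/\cR(\V)$ is \emph{equivariant} if it is $G$-invariant, commutes with $M$, and commutes with multiplication by locally constant functions on $H$.
\end{definition}

Our aim in this section is to construct such a map from intersection numbers.

\subsection{Moduli spaces and divisors}

Let $Y$ be the Lubin-Tate formal $O$-module over $\breve O$, with a principal polarization inducing conjugation on $O$, and let $\Y$ be its special fibre. Polarize $\X=\Y^n$ by an integral matrix in $H_\V$, so that $\Hom_O(\Y,\X)_\Q=\V$. On $\breve O$-schemes on which $p$ is locally nilpotent, consider tuples $(X,\iota,\lambda,\rho)$. Here $X$ is a $p$-divisible group with $O$-action $\iota$ and polarization $\lambda$, and the \emph{framing} $\rho$ is an $O$-linear quasi-isogeny to $\X$ over the special fibre that preserves polarizations. By \cite[Theorem 2.16, Proposition 2.9]{RZ}, which hold for all $p$, these tuples are represented by a formal scheme $\N^{\rm nv}$, formally locally of finite type over $\breve O$. The group $J$ acts on it.

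Over an affine open $\Spf A$, the universal object comes from $\Spec A$ \cite[Lemma 2.4.4]{dJ}. We call $\Spec A[1/p]$ the generic fibre. Its closed points come from maps of $A$ to the rings of integers of finite extensions of $\breve F$ \cite[\S7.1]{dJ}. Let $\mathcal U$ be the open and closed part of the generic fibre where $X$ has signature $(n-1,1)$ and the fibres of $\mathcal T=\Hom_O(\Ta_pY,\Ta_pX)$ are isometric to $\Lambda$.

A \emph{level} is a finite set $\bL$ of $O$-lattices in $V\oplus F^n$ having $\Gamma_0=\Lambda\oplus O^n$ as a member. Let $K_\bL\subset G$ be the subgroup that stabilizes each member. Choose $\nu$ with $p^\nu\Gamma_0\subset\Gamma$ for all $\Gamma\in\bL$. There is a projective $A$-scheme parametrizing, for each $\Gamma\in\bL$,
\begin{compactenum}[(a)]
\item an $O$-stable finite locally free subgroup of $X\times Y^n$ of order $[p^{-\nu}\Gamma:\Gamma_0]$, with quotient $X_\Gamma$;
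\item a line subbundle $\cL_\Gamma\subset\Lie X_\Gamma$ containing the image of $\iota(\zeta)-\zeta$.
\end{compactenum}
We equip $X_\Gamma$ with the quasi-isogeny $X\times Y^n\to X_\Gamma$ given by $p^{-\nu}$ times the projection. In this way $X_\Gamma$ is framed by $\X\times\Y^n$.

Over $\mathcal U$ the lines are unique, and the projective scheme is finite \'etale: it parametrizes families of lattices in $\mathcal T_\Q\oplus F^n$. Take the open and closed part where some isometry $\Lambda\simeq\mathcal T$ carries $(\Gamma)_{\Gamma\in\bL}$ to this family. Form its schematic closure, and complete along an ideal of definition of $A$. Schematic closure commutes with flat base change, so the results glue to a formal scheme $\N_\bL$. It is proper over $\N^{\rm nv}$, independent of $\nu$, and carries an action of $J$. We write $\N=\N_{\{\Gamma_0\}}$.

\begin{lemma}\label{models}
\begin{compactenum}[(i)]
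\item Let $\Spf B\subset\N_\bL$ be an affine open. The complete local ring of $B[1/p]$ at a closed point is the deformation ring of the Hodge filtration of $X$, as an $F$-stable Lagrangian subspace. It is regular of dimension $n-1$, and $B$ is $\breve O$-flat, reduced and of pure dimension $n$.
\item For $\bL\subset\bL'$, the map $\N_{\bL'}\to\N_\bL$ is proper, and is finite \'etale of degree $[K_\bL:K_{\bL'}]$ on generic fibres.
\item If $g\in G$ and $g\Gamma_0\in\bL$, there is an isomorphism $\N_\bL\simeq\N_{g^{-1}\bL}$ identifying the framed groups $X_\Gamma$ and $X_{g^{-1}\Gamma}$.
\end{compactenum}
\end{lemma}
\begin{proof}
Flatness and (ii) hold by construction, and it suffices to compute the complete local rings of $\mathcal U$. Let $z\in\mathcal U$ be a closed point with residue field $F'$, and let $R$ be a local Artin $F'$-algebra with residue field $F'$. An $R$-point lifting $z$, or a lift of the Hodge filtration to $R$, is defined over a finite $O_{F'}$-subalgebra $O_{F'}\oplus\mathfrak n\subset R$ with $\mathfrak n$ nilpotent and stable under divided powers. Grothendieck-Messing theory \cite[V.1.6]{Me} therefore identifies the two deformation problems, as in \cite[Proposition 5.17]{RZ}. The filtration is determined by its intersection with the conjugate eigenspace for $F$, which is an arbitrary hyperplane in an $n$-dimensional space. This proves (i).

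Over a $\Z_p$-flat ring, a quasi-homomorphism is a homomorphism if it is one on the generic fibre. So in (iii) we have $X_{g\Gamma_0}=X'\times Y^n$, where $X'$ is quasi-isogenous to $X$ and $\lambda$ induces a polarization of $X'$. Replacing $X$ by $X'$, and keeping all the $X_\Gamma$ and $\cL_\Gamma$, gives the morphism. Its inverse is obtained in the same way.
\end{proof}

\begin{definition}
For $\Gamma\in\bL$ and $y=(x,c)\in\V\oplus F^n$, let $Z_\Gamma(y)\subset\N_\bL$ be the closed formal subscheme on which $y$ lifts to a homomorphism $Y\to X_\Gamma$, and let $I_\Gamma(y)$ be its ideal. Put $Z(x)=Z_{\Gamma_0}(x,0)$, with ideal $I(x)$. Define $\varphi_{\Gamma,c}\in\sS(V)$ by $\varphi_{\Gamma,c}(v)=1_\Gamma(v,c)$.
\end{definition}

We shall use three elementary facts. The first follows from the quasi-isogenies among the $X_\Gamma$. The other two hold because, over a non-empty quasi-compact scheme $S\to\N_\bL$, the framings and their inverses have bounded denominators.
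\begin{compactenum}
\item[(Z1)] $Z_\Gamma(x,c)=Z_\Gamma(x,c')$ if $(0,c-c')\in\Gamma$. Also $Z_\Gamma(x,c)\subset Z_{\Gamma'}(p^\nu x,0)$ for large $\nu$, independent of $x$.
\item[(Z2)] The $y$ for which $S$ maps into $Z_\Gamma(y)$ form a lattice. The pullback of $Z_\Gamma(y)$ to $S$ depends only on $y$ modulo this lattice, and is empty for $y$ outside a compact set.
\item[(Z3)] An open subgroup of $J$ fixes the morphism $S\to\N_\bL$.
\end{compactenum}

Let $\Spec R\to\N_\bL$ be a morphism, and let $\mathfrak b\supset I_\Gamma(y)R$ be an ideal with nilpotent divided powers. Then $y$ induces an $O$-linear map $\mathbb D(Y)_R\to\mathbb D(X_\Gamma)_R$ of covariant crystals. The module $\mathbb D(Y)$ is free of rank one over $O\otimes_{\Z_p}\breve O$, so its Hodge filtration is $(\iota(\zeta)-\zeta)\mathbb D(Y)$. A fixed generator of this filtration therefore maps to an element
\begin{equation}\label{obsEqn}
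o_\Gamma(y)\in\mathfrak b\,\cL_\Gamma\subset\Lie X_\Gamma.
\end{equation}
This element is additive in $y$ and compatible with homomorphisms among the $X_\Gamma$. By \cite[V.1.6]{Me}, it vanishes modulo a divided power subideal of $\mathfrak b$ exactly when that subideal contains $I_\Gamma(y)R$.

\begin{lemma}\label{obs}
Let $I=I_\Gamma(y)$. There is a surjection $\cL_\Gamma^{-1}\to I/I^2$, so $I$ is locally principal. Moreover $I_\Gamma(py)+I^2=pI+I^2$.
\end{lemma}
\begin{proof}
Apply \eqref{obsEqn} to $y$ and $py$ on the square-zero thickening $V(I)\subset V(I^2)$, with trivial divided powers, working modulo ideals of definition and passing to the limit. Then use Nakayama's lemma.
\end{proof}

Below, a \emph{proper scheme} means a scheme that is proper over some $\breve O/p^\nu$.

\begin{lemma}\label{finite}
\begin{compactenum}[(i)]
\item If $x_1,\dots,x_n$ is a basis of $\V$, then every intersection $\bigcap_i Z_{\Gamma_i}(x_i,c_i)$ is a proper scheme.
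\item There is $\nu$ such that, at every $\F$-point of $\N_\bL$, the lattice $\Lambda_X=\Hom_O(\Y,X)\subset\V$ satisfies $p^\nu\Lambda_X^\sharp\subset\Lambda_X\subset\Lambda_X^\sharp$.
\item The irreducible components of the reduced scheme $(\N_\bL)_{\rm red}$ are proper, have compact open stabilizers in $J$, and form finitely many $J$-orbits.
\end{compactenum}
\end{lemma}
\begin{proof}
(i) By (Z1) it suffices to treat $\bigcap Z(x_i)$. The corresponding locus in $\N^{\rm nv}$ parametrizes isogenies $\bx\colon Y^n\to X$ that pull $\lambda$ back to the polarization $(\bx,\bx)$. Their kernels lie in a fixed finite group scheme, so $\bigcap Z(x_i)$ is a proper $p$-adic formal scheme. The operator $\iota(\zeta)-\zeta$ vanishes on $\Lie Y^n$, so on this locus a fixed power of $p$ kills it on $\Lie X$. By flatness of $\N_\bL$, its trace on $\Lie X$ is $\bar\zeta-\zeta$. Hence $p$ is nilpotent on the locus.

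(ii) A supersingular group of height $2n$ is related to $\Y^n$ by an isogeny of bounded degree \cite[Proposition 2.17]{RZ}. Thus $p^\nu=\sum f_ig_i$ with $f_i\colon\Y\to X$ and $g_i\colon X\to\Y$, and with $\nu$ bounded. Split these maps into $O$-linear and conjugate-linear parts, and fix a conjugate-linear isogeny $u$ of $\Y$. Then
\[
p^\nu=\sum f_i^+g_i^++\sum(f_i^-u)(u^{-1}g_i^-).
\]
So after a bounded increase of $\nu$ we may take all $f_i,g_i$ to be $O$-linear. Since $\deg\lambda=[\Lambda^\sharp:\Lambda]$, after another such increase $g_i=\lambda_Y^{-1}h_i^\vee\lambda$ with $h_i\in\Lambda_X$. Now $p^\nu x=\sum f_i\cdot(h_i,x)$ for all $x\in\V$, which proves (ii).

(iii) By (Z2), the $x$ for which $Z(x)$ contains a given component form a lattice. So the component is proper by (i), and its stabilizer is bounded. The stabilizer is open by (Z3). The Gram matrices of the lattices in (ii) lie in a compact subset of $H_\V$, so these lattices form finitely many $J$-orbits. Every $\F$-point therefore lies in a $J$-translate of one of finitely many proper schemes $\bigcap Z(x_i)$, and each of these meets finitely many components.
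\end{proof}

\begin{proposition}\label{cartier}
For $x\ne0$, the cycle $Z_\Gamma(x,c)$ is an effective Cartier divisor. On an affine open $\Spf B$, every minimal prime of $B/p$ that contains its ideal is open.
\end{proposition}
\begin{proof}
Let $\mathfrak q\supset I_\Gamma(x,c)$ be a minimal prime of $B$ or of $B/p$. The finitely many such minimal primes remain distinct modulo a small ideal of definition. By (Z3), an open subgroup $J_0\subset J$ therefore acts on $B$ and fixes $\mathfrak q$. Consider the subspace
\[
\{x'\in\V:\ I(p^\nu x')\subset\mathfrak q\text{ for some }\nu\}.
\]
It is $J_0$-stable, and it contains $x$ by (Z1). Since $J_0$ spans $\End_F\V$, it is all of $\V$. Lemma \ref{finite}(i) now shows that $\mathfrak q$ is open. In particular $p\in\mathfrak q$, so $\mathfrak q$ is not a minimal prime of $B$. As $B$ is reduced, a local generator of $I_\Gamma(x,c)$ is not a zero divisor.
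\end{proof}

Lemma \ref{obs} now gives
\begin{equation}\label{normal}
\cO(Z_\Gamma(y))|_{Z_\Gamma(y)}\simeq\cL_\Gamma|_{Z_\Gamma(y)}\qquad(y=(x,c),\ x\neq0).
\end{equation}

\subsection{Local intersection numbers}

Our models need not be regular, so we first record the intersection theory that we use. Let $D_1,\dots,D_r$ be effective Cartier divisors on $\N_\bL$, let $I$ be the sum of their ideals, and let $\cF$ be a coherent sheaf such that $S=V(I+\operatorname{Ann}\cF)$ is a proper scheme. Put
\[
\la D_1,\dots,D_r;\cF\ra=\chi(\cF\otimes^{\mathbb L}\cO_{D_1}\otimes^{\mathbb L}\dots\otimes^{\mathbb L}\cO_{D_r}),
\]
and omit $\cF$ when it is the structure sheaf. Dimensions and cycles of sheaves are always taken on the schemes $\Spec B$, for $\Spf B$ an affine open.

\begin{lemma}\label{inter}
\begin{compactenum}[(i)]
\item This number depends only on $\cF$, on $I$, and on the line bundles $\cO(D_i)|_S$.
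\item For sheaves of dimension at most $r$, it is an additive function of the $r$-dimensional cycle of $\cF$.
\end{compactenum}
\end{lemma}
\begin{proof}
The derived tensor product is the Koszul complex $K$, with $K_i=\bigoplus_{|\Sigma|=i}\cF(-D_\Sigma)$ and $D_\Sigma=\sum_{l\in\Sigma}D_l$. For large $m$ the subcomplex with terms $I^{m+1-i}K_i$ is exact \cite[IV.A.3]{Se}. Hence the number equals
\[
\sum_\Sigma(-1)^{|\Sigma|}\sum_{l\le m-|\Sigma|}\chi\big(S,\ \gr_I^l\cF\otimes\cO(-D_\Sigma)\big),
\]
which proves (i).

Let $\mathcal G$ be the sheaf defined by $(\gr_I\cF)[t]$ on the projective bundle $\operatorname{Proj}\operatorname{Sym}(\cO\oplus\bigoplus\cO(-D_i))$ over $S$. If $\dim\cF\le r$, then $\dim\mathcal G\le r$. For large $m$, the displayed sum is the intersection number of the $r$ line bundles $\cO(D_i)\otimes\cO(1)$ with $\mathcal G(m)$. It therefore depends only on the $r$-cycle of $\gr_I\cF$, and additively so \cite[VI.2]{Ko}. On an affine open, this cycle is additive in exact sequences of modules of dimension at most $r$, by the Artin-Rees lemma, and it vanishes for modules of smaller dimension. So it is determined by the $r$-cycle of $\cF$.
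\end{proof}

In particular $\la D_1,\dots,D_n\ra=\la D_2,\dots,D_n;\cO_{D_1}\ra$ is additive in each divisor.

\begin{remark}\label{modelRmk}
Let $f$ be a proper morphism from a flat formal scheme that is finite \'etale of degree $d$ on generic fibres. Then $f_*\cO$ has generic rank $d$, and the higher direct images are locally killed by powers of $p$. By the projection formula and Lemma \ref{inter}(ii), pullback by $f$ multiplies $\la D_1,\dots,D_n\ra$ by $d$. The proof of the lemma applies to any flat model. Taking $d=1$ and passing to a model dominating two given ones, we see that $\la Z(x_1),\dots,Z(x_n)\ra$ is the same on all flat models that are proper over $\N^{\rm nv}$, have generic fibre $\mathcal U$, and make the $Z(x_i)$ Cartier.
\end{remark}

The next result shows that a relation among divisors on the generic fibre holds for intersection numbers, up to an orbital integral. For a pair $\alpha=(\Gamma,c)$, write $Z_\alpha(x)=Z_\Gamma(x,c)$ and $\varphi_\alpha=\varphi_{\Gamma,c}$. Because $J$ acts on $\N_\bL$, intersection numbers attached to a basis $\bx$ of $\V$ depend only on $T=(\bx,\bx)$.

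\begin{proposition}\label{vertical}
Let $\Omega\subset\Q_p$ be open and closed. Suppose that a finite sum $\sum a_\alpha\varphi_\alpha$ vanishes at all $v\in V$ with $(v,v)\in\Omega$. Then for any $\alpha_2,\dots,\alpha_n$ the function
\[
T\longmapsto1_\Omega(T_{11})\sum_\alpha a_\alpha\la Z_\alpha(x_1),Z_{\alpha_2}(x_2),\dots,Z_{\alpha_n}(x_n)\ra
\]
belongs to $\cR(\V)$.
\end{proposition}
\begin{proof}
The $\varphi_\alpha$ are integer valued, so we may assume $a_\alpha\in\Z$. Put $D(x)=\sum a_\alpha Z_\alpha(x)$, for $x\neq0$ with $(x,x)\in\Omega$.

\emph{Step 1: $D(x)$ vanishes on the generic fibre.} Let $z$ be a closed point of the generic fibre lying on some $Z_\alpha(x)$. Then $x$ lifts to a quasi-homomorphism at $z$, and on Tate modules it gives a vector $v\in V$ with $(v,v)=(x,x)$. We have $z\in Z_\alpha(x)$ exactly when $\varphi_\alpha(v)=1$. If $z\in Z_\Gamma(y)$, then Lemma \ref{obs} and Nakayama's lemma give $I_\Gamma(p^\nu y)_z=I_\Gamma(y)_z$ for all $\nu\geq0$. By (Z1), all the $Z_\alpha(x)$ through $z$ therefore agree near $z$. Their total coefficient is $\sum a_\alpha\varphi_\alpha(v)=0$.

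By Proposition \ref{cartier}, the cycle of $D(x)$ is thus $\sum_E m_E(x)[E]$, where $E$ runs over the $(n-1)$-dimensional irreducible components of $(\N_\bL)_{\rm red}$. Set $m_E(x)=0$ when $(x,x)\notin\Omega$.

\emph{Step 2: $m_E$ extends to an element of $\sS(\V)$.} The complete local ring of $\N_\bL$ at the generic point of $E$ has dimension one. Normalize its irreducible components to obtain finitely many complete discrete valuation rings $R$ of mixed characteristic. The multiplicity of a Cartier divisor along $E$ is a fixed linear combination of its orders in these rings \cite[A.2, A.3]{Fu}. So it suffices to consider
\[
1_\Omega((x,x))\sum_{\alpha=(\Gamma,c)}a_\alpha\ord_R I_\Gamma(x,c).
\]
By (Z2), the function $y\mapsto\ord_RI_\Gamma(y)$ is the sum of the characteristic functions of a decreasing sequence of lattices. It has compact support, and is locally constant wherever it is finite. It remains to examine $x$ near $0$ when $0\in\Omega$. In this case $\sum a_\alpha\varphi_\alpha(0)=0$.

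If $\varphi_\alpha(0)=0$, then $(0,c)$ is not a homomorphism over $R$. So $\ord_RI_\Gamma(x,c)$ is finite and constant near $x=0$. If $\varphi_\alpha(0)=1$, then $I_\Gamma(x,c)=I_\Gamma(x,0)$, and this ideal lies in $p^2R$ for small $x$. The divided powers on $p^2R$ are topologically nilpotent, also when $p=2$, and they preserve every smaller ideal. So $\ord_RI_\Gamma(x,0)$ is the order of the element $o_\Gamma(x,0)\in\cL_\Gamma$ of \eqref{obsEqn}. The quasi-isogenies identify the lines $\cL_\Gamma[1/p]$ for the various $\Gamma$, and they identify these elements. Hence the orders differ by constants independent of $x$. As the corresponding coefficients $a_\alpha$ sum to zero, the total is constant for small $x\ne0$.

\emph{Step 3.} By Lemma \ref{inter}(ii), the function in the proposition is $\sum_Ef_E(\bx)$, where
\[
f_E(\bx)=m_E(x_1)\cdot\deg\prod_{i=2}^nc_1\big(\cO(Z_{\alpha_i}(x_i))|_E\big).
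\]
If $E\subset Z_\Gamma(y)$, then $\cO(Z_\Gamma(y))|_E=\cL_\Gamma|_E$ by \eqref{normal}. Otherwise this bundle is $\cO_E(Z_\Gamma(y)\cap E)$. In both cases it depends only on the scheme $Z_\Gamma(y)\cap E$. By (Z2) and Step 2, $f_E$ extends to an element of $\sS(\V^n)$. Also $f_{jE}(j\bx)=f_E(\bx)$ for $j\in J$. Writing $J_E$ for the stabilizer of $E$, we obtain
\[
\sum_Ef_E(\bx)=\sum_{E\bmod J}\vol(J_E)^{-1}\Orb_{f_E}(T),
\]
and this is a finite sum by Lemma \ref{finite}(iii).
\end{proof}

\begin{theorem}\label{geom}
There is an equivariant map $\mathbf I\colon\sS(V^n)\to\cC/\cR(\V)$ such that, for every level $\bL$ and all pairs $\alpha_i\in\bL\times F^n$, the class $\mathbf I(\varphi_{\alpha_1}\otimes\dots\otimes\varphi_{\alpha_n})$ is represented by
\[
T\longmapsto e^{-1}\vol(K_\bL)\,\la Z_{\alpha_1}(x_1),\dots,Z_{\alpha_n}(x_n)\ra.
\]
\end{theorem}
\begin{proof}
By Lemma \ref{models}(ii) and Remark \ref{modelRmk}, this function is unchanged when $\bL$ is enlarged. For $\mathbf c\in(F^n)^n$ put $\varphi_{\Gamma,\mathbf c}=\bigotimes\varphi_{\Gamma,c_i}$. These functions span $\sS(V^n)$: if $\mathbf c$ is the standard basis and $\Gamma=\Lambda_1+\sum O(v_i,c_i)$ for a lattice $\Lambda_1\subset V$, we get the characteristic function of $\bv+\Lambda_1^n$. Proposition \ref{vertical}, applied with $\Omega=\Q_p$ in each variable, shows that $\mathbf I$ is a well-defined linear map to the space of all functions on $H_\V$ modulo $\cR(\V)$.

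Invariance under $G$ follows from Lemma \ref{models}(iii). Compatibility with diagonal matrices follows from
\[
Z_\Gamma(ax,c)=Z_{a^{-1}\Gamma}(x,a^{-1}c),\qquad\varphi_{\Gamma,c}(av)=\varphi_{a^{-1}\Gamma,a^{-1}c}(v).
\]
Let $m\in GL_n(O)$. Then $\varphi_{\Gamma,\mathbf cm}(\bv m)=\varphi_{\Gamma,\mathbf c}(\bv)$. Replacing $(\bx,\mathbf c)$ by $(\bx m,\mathbf cm)$ does not change the scheme $\bigcap Z_\Gamma(x_i,c_i)$, and the line bundles of all the divisors involved restrict to $\cL_\Gamma$ on it. By Lemma \ref{inter}(i), the intersection number is unchanged. Thus $\mathbf I$ commutes with $M$.

For $m$ close to $1$, (Z1) allows us to replace $\mathbf cm$ by $\mathbf c$, so the intersection number is fixed by an open subgroup of $M$. By (Z1) it also vanishes unless $p^{2\nu}T$ is integral, for a fixed $\nu$. So $\mathbf I$ takes values in $\cC/\cR(\V)$.

Finally, let $\beta(T)=1_\Omega(T_{11})$. Proposition \ref{vertical} gives $\beta\,\mathbf I((1-\beta)\varphi)=0$ and $(1-\beta)\,\mathbf I(\beta\varphi)=0$. Hence $\mathbf I(\beta\varphi)=\beta\,\mathbf I(\varphi)$. Using $M$, the same holds for $\beta(T)=1_\Omega(a^*Ta)$ with $a\in F^n$. The linear forms $a^*Ta$ span the dual of $H$, so on any compact set these $\beta$ generate the algebra of locally constant functions.
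\end{proof}

For a basis $\bx$ of $\V$ with Gram matrix $T$, put
\[
\Int(T)=\la Z(x_1),\dots,Z(x_n)\ra\qquad\text{on }\N.
\]
The following is the only intersection calculation that we need.

\begin{proposition}\label{geomGrowth}
Let $T_r=T^\flat\oplus p^{2r}t\in H_\V$. For large $r$,
\[
\Int(T_{r+1})-\Int(T_r)=e\,N_\Lambda(T^\flat\oplus0).
\]
\end{proposition}
\begin{proof}
Let $(\bx^\flat,x_n)$ have Gram matrix $T_0$, and put $Z^\flat=\bigcap_{i<n}Z(x_i)$.

\emph{Step 1: $Z^\flat$ is a proper $p$-adic formal scheme.} The integral lattices containing $\bx^\flat$ lie in a fixed bounded set. Indeed, integrality of inner products bounds the projection of a vector to the span of $\bx^\flat$, and integrality of its norm then bounds the projection to $Fx_n$. By Lemma \ref{finite}(ii), a fixed multiple $p^\nu x_n$ lies in $\Lambda_X$ at all $\F$-points of $Z^\flat$. So the reduced scheme of $Z^\flat$ is proper.

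Suppose that $p$ does not generate an ideal of definition of $Z^\flat$. Then there is a map $\Spf\F[[u]]\to Z^\flat$ that kills no ideal of definition. Over $\F((u))$, the group $X$ is isogenous to $\Y^{n-1}\times X_1$, where $X_1$ has height $2$, dimension $1$, and an action of the field $F$ up to isogeny. So $X$ is supersingular there. An isoclinic $p$-divisible group over $\F[[u]]$ is isogenous to a constant one \cite[Theorem 2.1 and \S3]{OZ}. Hence a multiple of every vector of $\V$ lifts to $\F[[u]]$, contradicting Lemma \ref{finite}(i).

\emph{Step 2: the generic fibre of $Z^\flat$ is reduced and has $N_\Lambda(T^\flat\oplus0)$ geometric points.} At such a point, the images of the Hodge filtration of $Y$ under $x_1,\dots,x_{n-1}$ span the hyperplane that occurs in the proof of Lemma \ref{models}(i). So the tangent space of $Z^\flat$ there is zero.

Let $\bar Y$ be $Y$ with the conjugate action. Identify $\X$ up to isogeny with the special fibre of $X^\circ=Y^{n-1}\times\bar Y$, in such a way that $\bx^\flat$ gives the first factor and the two factors are orthogonal. The polarization lifts to $X^\circ$ up to a scalar. At a geometric point of the generic fibre of $Z^\flat$, the complement of $Y^{n-1}$ in $X$ has signature $(0,1)$. It is therefore isomorphic to $\bar Y$, by the uniqueness of Lubin-Tate modules. Since $\End_O(\bar\Y)=O$ lifts to $\bar Y$, the framing lifts to a quasi-isogeny $X\to X^\circ$. Thus the points correspond to the lattices isometric to $\Lambda$ and containing $\bx^\flat$ in
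\[
V^\circ=\Hom_O(\Ta_pY,\Ta_pX^\circ)_\Q.
\]
The complements of $\bx^\flat$ in $\V$ and in $V^\circ$ are the conjugate-linear parts of the division algebra $\End(\Y)_\Q$ and of the matrix algebra $\End(\Ta_pY)_\Q$, each with the same multiple of the reduced norm. These lines are not isometric. So $V^\circ\simeq V$, and the count follows.

\emph{Step 3.} By Step 1 and (Z2), for large $r$ the vector $x=p^rx_n$ satisfies $I(x)\cO_{Z^\flat}\subset p^2\cO_{Z^\flat}$. Let $\mathfrak d$ be the ideal of the effective divisor $D=Z(px)-Z(x)$. Lemma \ref{obs} gives $\mathfrak d+I(x)=(p)+I(x)$, and hence $\mathfrak d\cO_{Z^\flat}=p\cO_{Z^\flat}$. By \eqref{normal}, the bundle $\cO(D)$ is trivial on $Z(x)$. So Lemma \ref{inter} gives
\[
\Int(T_{r+1})-\Int(T_r)=\la Z(x_1),\dots,Z(x_{n-1}),\operatorname{div}p\ra=\sum_i(-1)^i\big(\chi(\mathcal H_i/p)-\chi(\mathcal H_i[p])\big),
\]
where the $\mathcal H_i$ are the Koszul homology sheaves of the first $n-1$ divisors. Torsion sheaves contribute zero. By Step 2, $\mathcal H_i$ is torsion for $i>0$, and $\mathcal H_0$ modulo torsion is finite flat over $\breve O$ of rank $N_\Lambda(T^\flat\oplus0)$. Since $\breve O/p$ has length $e$, the result follows.
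\end{proof}

\section{A uniqueness theorem for derivatives of Whittaker functions}

\subsection{Whittaker functions}

Let $\chi$ be the quadratic character of $F/\Q_p$, let $\eta$ be a unitary character of $F^\times$ extending $\chi^n$, and let $\psi$ be the standard character of $\Q_p$. In $U(n,n)$ put
\[
m(a)=\sm{a&\\&a^{*-1}},\qquad n(b)=\sm{1&b\\&1},\qquad n^-(b)=\sm{1&\\b&1},\qquad w=\sm{&-1\\1&}.
\]
Let $I(s,\eta)$ be the space of smooth functions on $U(n,n)$ satisfying
\[
\Phi(n(b)m(a)g)=\eta(\det a)\,|\det a|_F^{(s+n)/2}\,\Phi(g).
\]
For $\varphi$ in $\sS(V^n)$ or $\sS(\V^n)$, let $\Phi_\varphi(s)$ be the standard section whose value at $s=0$ is $g\mapsto(\omega(g)\varphi)(0)$, where $\omega$ is the Weil representation. For a holomorphic section $\Phi$ and non-degenerate $T$, put
\[
W_T(s,\Phi)=\int_H\Phi(wn(b),s)\,\psi(-\tr Tb)\,db.
\]
We use the following known results, which hold for every $p$.
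\begin{compactenum}
\item[(W1)] The integral converges absolutely for large $\operatorname{Re}s$ and continues to an entire function. For $\varphi\in\sS(V^n)$ one has $W_T(0,\Phi_\varphi)=\gamma_V\Orb_\varphi(T)$, with a constant $\gamma_V\ne0$. The same holds for $\V$. See \cite[\S3]{KS} and \cite[\S10]{KR3}.
\item[(W2)] The map $\varphi\mapsto\Phi_\varphi(0)$ embeds the coinvariant spaces $\sS(V^n)_G$ and $\sS(\V^n)_J$ in $I(0,\eta)$, and $I(0,\eta)$ is their direct sum. These are theorems of Rallis and of Kudla and Sweet, see \cite[\S1, Theorem 1.2]{KS}.
\end{compactenum}
Up to a constant, $b\mapsto\Phi_\varphi(wn(b),0)$ is the Fourier transform of the integrable function $\Orb_\varphi$. The big cell is dense, so (W2) implies that $\Orb$ identifies $\sS(V^n)_G$ with $\cR(V)$.

For $\varphi\in\sS(V^n)$ and $T\in H_\V$, define
\[
\mathbf W(\varphi)(T)=\frac{W_T'(0,\Phi_\varphi)}{\gamma_V\log p}.
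\]

\begin{proposition}\label{analytic}
\begin{compactenum}[(i)]
\item $\mathbf W$ defines an equivariant map $\sS(V^n)\to\cC/\cR(\V)$.
\item For $T_r=T^\flat\oplus p^{2r}t\in H_\V$ and large $r$, one has
$\mathbf W(\varphi)(T_{r+1})-\mathbf W(\varphi)(T_r)=\Orb_\varphi(T^\flat\oplus0)$.
\end{compactenum}
\end{proposition}
\begin{proof}
(i) A change of variables gives
\[
W_T(s,n(b)\Phi)=\psi(\tr Tb)\,W_T(s,\Phi),\qquad W_T(s,m(a)\Phi)=\eta(\det a)|\det a|_F^{(n-s)/2}\,W_{a^*Ta}(s,\Phi).
\]
A standard section is fixed by an open subgroup independent of $s$, so $\mathbf W(\varphi)\in\cC$. For $g=n(b)$ or $m(a)$, we have $g\Phi_\varphi(s)-\Phi_{\omega(g)\varphi}(s)=s\Psi(s)$ with $\Psi$ holomorphic. By (W1) and (W2), the restriction of $W_T(0,\Psi)$ to $H_\V$ lies in $\cR(\V)$, and $W_T(0,\Phi_\varphi)$ vanishes on $H_\V$. Differentiating the two formulas at $s=0$ therefore shows that $\mathbf W$ commutes, modulo $\cR(\V)$, with $M$ and with the characters of $H$. On any compact set these characters span the locally constant functions.

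(ii) Take $\operatorname{Re}s$ large, and regard $\Phi=\Phi_\varphi(s)$ as a function of the last $n$ rows of its argument. Use the coordinates
\[
b=\begin{pmatrix}b'+\beta uu^*&\beta u\\\beta u^*&\beta\end{pmatrix},\qquad db=|\beta|^{2n-2}\,db'\,du\,d\beta,
\]
with $b'\in\Herm_{n-1}(F)$, $u\in F^{n-1}$ and $\beta\in\Q_p^\times$. For large $|\beta|$, the section is fixed by $n^-(\diag(0,\dots,0,-\beta^{-1}))$. Translate by this element, and then remove the factor $\sm{1&\beta u\\0&\beta}$ from the left. This gives
\[
\Phi(wn(b))=\chi(\beta)^n|\beta|^{-s-n}\ \Phi\begin{pmatrix}1&-u&b'&0\\0&0&u^*&1\end{pmatrix}.
\]
The last matrix is obtained from its value at $u=0$ by right multiplication by $m\sm{1&-u\\0&1}$. So the last factor is invariant under translation of $u$ by a lattice independent of $s$.

For $T=T^\flat\oplus t$ we have $\tr Tb=\tr T^\flat b'+\beta u^*T^\flat u+t\beta$. For large $|\beta|$, the Gauss integral of $\psi(-\beta u^*T^\flat u)$ vanishes on the non-trivial cosets of the lattice just mentioned. On the lattice itself it is a constant times $\chi(\beta)^{n-1}|\beta|^{1-n}$. Consequently
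\[
W_t(s):=W_{T^\flat\oplus t}(s,\Phi)=\int_{\Q_p}f_s(\beta)\,\psi(-t\beta)\,d\beta,\qquad f_s(\beta)=C(s)\chi(\beta)|\beta|^{-s-1}\ \text{ for }|\beta|\gg0,
\]
where $f_s$ is integrable and independent of $t$, and the bound on $|\beta|$ is independent of $s$. Writing $\psi=1+(\psi-1)$, we find $W_t(s)=A(s)+B(s)\chi(t)|t|^s$ for all sufficiently small $t$, uniformly in $s$.

Choose a non-zero $\epsilon\in\Z_p$ with $\chi(\epsilon)=-1$. For small $t$ it follows that
\[
(1+|\epsilon|^s)\big(W_{p^2t}(s)-W_t(s)\big)=(1-p^{-2s})\big(W_{\epsilon t}(s)-W_t(s)\big).
\]
Both sides are entire. If $T^\flat\oplus t\in H_\V$, then $W_t(0)=W_{p^2t}(0)=0$, and differentiation gives $W'_{p^2t}(0)-W'_t(0)=W_{\epsilon t}(0)\log p$. Now apply (W1).
\end{proof}

\subsection{Uniqueness}

\begin{theorem}\label{unique}
Let $\mathbf D\colon\sS(V^n)\to\cC/\cR(\V)$ be equivariant. Suppose that for each $T^\flat\oplus t\in H_\V$ there is a $\varphi$ with $\Orb_\varphi(T^\flat\oplus0)\ne0$ for which $\mathbf D(\varphi)(T^\flat\oplus p^{2r}t)$ is bounded as $r\to\infty$. Then $\mathbf D=0$.
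\end{theorem}

The boundedness condition does not depend on the representative of $\mathbf D(\varphi)$. We prove the theorem at the end of this subsection, by induction on $n$. The induction handles a neighbourhood of every non-zero matrix, and the next proposition handles the zero matrix.

Let $\sigma_j$ be the space of locally constant functions $\xi$ on $j\times n$ matrices of rank $j$ over $F$ such that
\[
\xi(ay)=|\det a|_F^{-(n-j)}\xi(y)\qquad(a\in GL_j(F)).
\]
The group $M$ acts by right translation, and $\sigma_0$ is the trivial representation.

\begin{proposition}\label{rigid}
Let $n\ge2$, and let $j\geq0$ be at most the Witt index of $V$. Every linear map $\delta\colon\sigma_j\to\cC/\cR(\V)$ that commutes with $M$ is zero.
\end{proposition}
\begin{proof}
The representation $I(0,\eta)$ is unitary. Restriction to the big cell, followed by the Fourier transform, identifies its Hilbert completion with $L^2(H)$. Under this identification, $n(b)$ acts by $\psi(\tr Tb)$, and $m(a)$ acts by a scalar multiple of our action of $a\in M$. The operator by which $a\in M$ acts has norm $|\det a|_F^{-n/2}$. By (W2),
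\begin{equation}\label{smooth}
\text{the vectors of $L^2(H)$ with open stabilizer in $U(n,n)$ form the space $\cR(V)\oplus\cR(\V)$.}
\end{equation}

Let $f\in\cC$ represent $\delta(\xi)$. The scalar matrix $[p]\in M$ acts on $\sigma_j$ by $\mu=p^{2j(n-j)}$, so $g=[p]f-\mu f$ lies in $\cR(\V)$. As $f$ has bounded support, we have pointwise
\begin{equation}\label{series}
f=\sum_{r\ge0}\mu^r[p]^{-r-1}g.
\end{equation}
The operator $[p]^{-1}$ has norm $p^{-n^2}$, and $\mu\le p^{n^2/2}$. Hence $f\in L^2(H)$.

\medskip\noindent\emph{Case 1: $(n,j)\ne(2,1)$.}
Let $\mathscr H_r\subset L^2(H)$ be the closed subspace fixed by all $n^-(\diag(0,\dots,0,\beta))$ with $\beta\in p^r\Z_p$. Put $\mathscr H=\bigcup_r\mathscr H_r\supset\cR(\V)$. Let $\sigma'\subset\sigma_j$ consist of the $\xi$ for which $\delta(\xi)$ is represented in $\mathscr H$.

It suffices to prove $\sigma'=\sigma_j$. Indeed, applying this to the translates of $\xi$ shows that $f$ is fixed by $n^-(\beta aa^*)$ for each $a\in F^n$ and small $\beta$. Finitely many matrices $aa^*$ span $H$, so $f$ is fixed by an open subgroup of $n^-(H)$. Since $f\in\cC$, it is also fixed by open subgroups of $m(M)$ and $n(H)$. Then \eqref{smooth} gives $f\in\cR(\V)$.

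Let $Q\subset M$ be the group of matrices with last row $(0,\dots,0,1)$. The group $m(Q)$ centralizes the elements defining $\mathscr H_r$, so $Q$ preserves each $\mathscr H_r$. The scalar matrices preserve $\mathscr H$. Thus $\sigma'$ is stable under $F^\times Q$. For $A=\sum c_im_i\in\C[Q]$ put $\|A\|=\sum|c_i|\,|\det m_i|_F^{-n/2}$. Then
\begin{equation}\label{contract}
\|A\|<1\ \text{ and }\ \xi-A\xi\in\sigma'\quad\Longrightarrow\quad\xi\in\sigma'.
\end{equation}
For if $f-Af\in\mathscr H_r$, then $f=\sum_{i\ge0}A^i(f-Af)\in\mathscr H_r$.

We apply \eqref{contract} three times, following the Bernstein-Zelevinsky filtration \cite{BZ} of $\sigma_j|_Q$. Write $\tau=|p^{-1}|_F=p^2$. In the chart $y=(1_j\ \ y'\ \ b)$, with $y'\in M_{j,n-j-1}(F)$ and $b\in F^j$, every Schwartz function of $(y',b)$ extends by zero to an element of $\sigma_j$. Translations of $(y',b)$, and unipotent row operations on $(y'\ b)$, are induced by elements of $Q$ of determinant one.

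(a) \emph{Functions on the chart with $\int\xi(y',b)\,db=0$ for all $y'$ lie in $\sigma'$.} Here we may assume $j\geq1$, and so $n\geq3$. Let $\theta$ be a non-trivial character of $O$, and let $\mathfrak f\subsetneq O$ be the largest ideal in its kernel. Let $\xi$ equal $\theta(b_1)$ when $(y',b)$ is integral, and zero otherwise. Put $h=\diag(1,p^{-1},\dots,p^{-1},1)\in Q$. Then $\tau^{(j-1)(n-j)}h\xi$ equals $\theta(b_1)$ on the set
\[
y'\text{ integral with first row divisible by }p,\qquad b_1\in O,\qquad b_2,\dots,b_j\in p^{-1}O,
\]
and is zero elsewhere.

Summing $\tau^{n-j-1}$ translates removes the divisibility condition on the first row. Next, average over the row operations that add $\sum_{i>1}a_i\cdot(\text{row }i)$ to the first row, with $a_i\in\mathfrak f$. If $b_2,\dots,b_j\in O$, the function is unchanged. Otherwise $\sum a_ib_i$ is equidistributed in a fractional ideal containing $\pi^{-1}\mathfrak f$, and the average of $\theta1_O$ vanishes. We have recovered $\xi$. So $\xi=A\xi$ with $A\in\C[Q]$ and
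\[
\log_\tau\|A\|\le(j-1)(n-j)+(n-j-1)-\frac{n(n-2)}2\le-\frac{(n-2)^2}4<0.
\]
Hence $\xi\in\sigma'$. Using $GL_j(O)$, we may replace $\theta(b_1)$ by any non-trivial character of $O^j$. The group $F^\times Q$ translates and rescales $y'$ and $b$ independently, and (a) follows.

(b) \emph{All Schwartz functions on the chart lie in $\sigma'$.} Put $h'=\diag(p^{-1},\dots,p^{-1},1)\in Q$. Then $(h'\xi)(y',b)=\tau^{-j(n-j)}\xi(y',pb)$. With $A=\tau^{j(n-j-1)}h'$, part (a) gives $\xi-A\xi\in\sigma'$, and
\[
\log_\tau\|A\|=j(n-j-1)-n(n-1)/2<0.
\]
This proves (b), and finishes the case $j=0$. Translating the chart by $GL_{n-1}(F)$, we see that $\sigma'$ contains every $\xi$ that vanishes on the closed set where the first $n-1$ columns have rank $j-1$.

(c) \emph{All of $\sigma_j$ lies in $\sigma'$.} On that closed set, $h'\xi=\tau^{-(j-1)(n-j)}\xi$. With $A=\tau^{(j-1)(n-j)}h'$ we therefore have $\xi-A\xi\in\sigma'$, and
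\[
\log_\tau\|A\|=(j-1)(n-j)-n(n-1)/2<0.
\]
This completes Case 1.

\medskip\noindent\emph{Case 2: $(n,j)=(2,1)$.}
Now $V$ is split, so $\V$ is anisotropic, $J$ is compact, and $\cR(\V)=\sS(\V^2)^J$. By \eqref{series}, $f$ extends to a locally constant function on $\V^2\setminus\{0\}$. Put
\[
f_\xi=\lim_{r\to\infty}\mu^{-r}[p]^rf=f+\sum_{r\ge0}\mu^{-r-1}[p]^rg.
\]
This depends only on $\xi$, and $\xi\mapsto f_\xi$ commutes with $M$. The last sum is locally constant on all of $\V^2$. So $f_\xi$ is locally constant away from $0$, and it suffices to show that $f_\xi=0$.

Fix a basis $\bx$ of $\V$ and a compact open subgroup $K\subset M$. The functional $\ell(\xi)=\int_Kf_\xi(\bx a)\,da$ is smooth. By the duality of induced representations, there is a $\tilde\xi\in\sigma_1$ with
\[
\ell(\xi)=\int_F\xi(1,b)\,\tilde\xi(1,b)\,db.
\]
Take $\xi(1,b)=1_O(b)$ and $\xi_r=\diag(1,p^r)\xi$. For $r\geq0$ and $a\in K$, the points $\bx a\diag(1,p^r)$ stay in a compact subset of $\V^2\setminus\{0\}$. So $\ell(\xi_r)=\int_{p^{-r}O}\tilde\xi(1,b)\,db$ is bounded. Since $\tilde\xi(1,b)=|b|_F^{-1}\tilde\xi(0,1)$ for large $b$, this forces $\tilde\xi(0,1)=0$.

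The family of functionals $\ell$, for varying $\bx$ and $K$, is stable under $M$, and $M$ is transitive on non-zero rows. So every $\tilde\xi$ vanishes. Hence $f_\xi$ vanishes on all bases, and therefore identically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Suppose $n=1$. If $\varphi(0)=0$, then $\varphi=\beta\varphi$ for some $\beta\in\sS(H_V)$. Since $\beta$ kills $\cC$, we get $\mathbf D(\varphi)=0$. Thus $\mathbf D(\varphi)=\varphi(0)f$, where $f\in\cC$ satisfies $af-f\in\cR(\V)$ for all $a\in F^\times$. The value of $af-f$ near $0$ defines a homomorphism $F^\times\to\C$. It is trivial on an open subgroup, and it is trivial on $p$ by the boundedness hypothesis. So it vanishes. Taking for $a$ the element $p$ and finitely many coset representatives, we see that $f$ is constant near $0$. Hence $f\in\cR(\V)$.

Now let $n\ge2$, and view $\mathbf D$ as a map on $\cR(V)$. For $t_1\in\Q_p^\times$, write $V=\la t_1\ra\oplus V'$ and $\V=\la t_1\ra\oplus\V'$, and let $v_1$ generate the first summand of $V$. Consider restriction of functions to the slice $\{t_1\oplus T'\}$. The tuples in $V^n$ over this slice form the closed set $G\times^{U(V')}(V')^{n-1}$, and
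\[
\Orb_\varphi(t_1\oplus T')=\int_{G/U(V')}\Orb_{\varphi(gv_1,\,g\,\cdot\,)}(T')\,dg.
\]
The integrand is locally constant in $g$ and compactly supported, uniformly in $T'$. So restriction maps $\cR(V)$ into $\cR(V')$. It is onto, because Schwartz functions extend from closed sets. Likewise $\cR(\V)$ maps onto $\cR(\V')$.

Every matrix whose first row is close to $(t_1,0,\dots,0)$ is carried into the slice by an element $\sm{a&b\\0&1}\in M$ close to $1$. Therefore an element of $\cR(V)$, or of $\cC/\cR(\V)$, restricts to zero exactly when it is killed by the characteristic function of such a neighbourhood of the slice. So $\mathbf D$ induces a map $\mathbf D'$ for the pair $(V',\V')$. This map is equivariant, and it inherits the boundedness hypothesis. By induction $\mathbf D'=0$.

Every non-zero matrix in $H$ is $M$-equivalent to a point of such a slice. By compactness, $\beta\mathbf D(\varphi)=0$ for all $\beta\in\sS(H\setminus\{0\})$. Hence $\mathbf D$ kills every $\varphi$ that vanishes on the null cone $\{\bv:(\bv,\bv)=0\}$.

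Let $\sS_j\subset\sS(V^n)$ consist of the functions vanishing on the null tuples of rank less than $j$. We have shown that $\mathbf D(\sS_j)=0$ when $j$ exceeds the Witt index of $V$. For smaller $j$, the linearly independent null $j$-tuples form a single $G$-orbit $\Xi_j$, by Witt's theorem. The quotient of the Haar measures on $V^j$ and $\Herm_j(F)$ is a $G$-invariant measure on $\Xi_j$, and $a\in GL_j(F)$ scales it by $|\det a|_F^{n-j}$. The null $n$-tuples of rank $j$ form a locally trivial bundle over a Grassmannian, with fibre $\Xi_j$. So the map
\[
\varphi\longmapsto\Big(y\mapsto\int_{\Xi_j}\varphi(\bv y)\,d\bv\Big)
\]
identifies $(\sS_j/\sS_{j+1})_G$ with $\sigma_j$. If $\mathbf D(\sS_{j+1})=0$, Proposition \ref{rigid} now gives $\mathbf D(\sS_j)=0$. Descending to $\sS_0=\sS(V^n)$ completes the proof.
\end{proof}

\subsection{The local identity}

\begin{theorem}\label{localThm}
For every quadratic extension $F/\Q_p$ and every integral lattice $\Lambda$, one has $\mathbf I=\mathbf W$. That is, for any level $\bL$ and any $\varphi=\varphi_{\alpha_1}\otimes\dots\otimes\varphi_{\alpha_n}$ with $\alpha_i\in\bL\times F^n$, there is $\varphi'\in\sS(\V^n)$ such that
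\[
\frac{\vol(K_\bL)}e\,\la Z_{\alpha_1}(x_1),\dots,Z_{\alpha_n}(x_n)\ra=\frac{W_T'(0,\Phi_\varphi)}{\gamma_V\log p}+\Orb_{\varphi'}(T)
\]
for all bases $\bx$ of $\V$, where $T=(\bx,\bx)$.
\end{theorem}
\begin{proof}
The map $\mathbf D=\mathbf I-\mathbf W$ is equivariant, by Theorem \ref{geom} and Proposition \ref{analytic}(i). By Propositions \ref{geomGrowth} and \ref{analytic}(ii), $\mathbf D(1_{\Lambda^n})$ is eventually constant along every sequence $T^\flat\oplus p^{2r}t$. By $M$-equivariance, the same holds for the characteristic function of $(p^{-\nu}\Lambda)^n$. Its orbital integral at a given $T^\flat\oplus0$ is positive for large $\nu$. So Theorem \ref{unique} applies.
\end{proof}

For a lattice $\Lambda'$ with Gram matrix $S$, put $\kappa(\Lambda')=W_S(0,\Phi_{\Lambda'})\ne0$. By (W1),
\begin{equation}\label{count}
W_T(0,\Phi_{\Lambda'})=\kappa(\Lambda')\,N_{\Lambda'}(T).
\end{equation}
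In terms of representation densities, $N_{\Lambda'}(T)=\alpha(S,T)/\alpha(S,S)$.

\begin{corollary}\label{localCor}
There is a unique finitely supported function $c$ on the isometry classes of lattices in $\V$ such that
\begin{equation}\label{localEqn}
\Int(T)=\frac{e\,W_T'(0,\Phi_\Lambda)}{\kappa(\Lambda)\log p}+\sum_{\Lambda'}c(\Lambda')\,N_{\Lambda'}(T)\qquad\text{for all }T\in H_\V.
\end{equation}
Let $d(\Lambda'')$ be the left side minus the first term on the right, evaluated at a Gram matrix of $\Lambda''$. Then
\[
c(\Lambda')=\sum_{\Lambda'\subset\Lambda''\subset\pi^{-1}\Lambda'}(-1)^i\,|O/\pi|^{i(i-1)/2}\,d(\Lambda''),\qquad i=\dim_{O/\pi}\Lambda''/\Lambda'.
\]
\end{corollary}
\begin{proof}
By Theorem \ref{localThm}, $d=\Orb_{\varphi'}$ for some $\varphi'\in\sS(\V^n)$. Both terms of $d$ are invariant under $GL_n(O)$, so by averaging we may assume that $\varphi'$ is too. Choose a lattice $\Lambda_1$ such that $\varphi'$ is invariant under translation by $\Lambda_1^n$. Two surjections from $O^n$ onto a finite module differ by an element of $GL_n(O)$. Hence $\varphi'(\bx)$ depends only on the lattice $\Lambda_1+\sum Ox_i$, and it vanishes for all but finitely many such lattices. By inclusion-exclusion, $\varphi'$ is a finite linear combination of functions $1_{\Lambda'^n}$. This gives \eqref{localEqn}, which says that $d(\Lambda'')=\sum_{\Lambda'\supset\Lambda''}c(\Lambda')$. M\"obius inversion gives the formula for $c$, and hence its uniqueness.
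\end{proof}

By uniqueness, the constants agree with those of \cite{Sa,Lu,HLSY} in the cases treated there. When $p$ is odd, $F/\Q_p$ is unramified and $\Lambda$ is self-dual, the theorem of Li and Zhang \cite[Theorem 3.4.1]{LZ} is precisely \eqref{localEqn} with $c=0$.

\section{Global cycles and the Eisenstein series}

We return to the notation of the introduction.

\subsection{Hermitian spaces and the support of the cycles}

Let $T\in\Herm_n(k)$ be positive definite, and let $V_T$ be $k^n$ with the form $T$. Put
\[
\Diff(T,L)=\{\ell\text{ prime}:\ V_T\otimes\Q_\ell\not\simeq L\otimes\Q_\ell\}.
\]
This set contains no split prime, but it may contain ramified primes. The invariants of the two spaces at infinity differ, so by the product formula it has odd cardinality.

\begin{lemma}\label{support}
If $\Zed(T)$ has a geometric point, then that point has characteristic $p>0$ and $\Diff(T,L)=\{p\}$.
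\end{lemma}
\begin{proof}
Such a point gives an $o_k$-linear isogeny $E^n\to A$. In characteristic zero this contradicts the signature of $A$. In characteristic $p$, it identifies $V_T\otimes\Q_\ell$ with $\Hom_{o_k}(\Ta_\ell E,\Ta_\ell A)_\Q$ for all $\ell\ne p$. These Tate lattices are locally constant on $\M[1/\ell]$, and $\M$ is flat, so they are isometric to $L_\ell$. Thus $\Diff(T,L)\subset\{p\}$, and equality holds by parity.
\end{proof}

\subsection{$p$-adic uniformization of the cycles}

Write $\Int_p$ for the function $\Int$ of \S2 attached to $F=k_p$ and $\Lambda=L_p$. The lattice counts $N_{L_\ell}$, and the identity \eqref{count}, make sense and hold at split primes as well \cite[\S10]{KR3}.

\begin{proposition}\label{globalGeom}
Suppose $\Diff(T,L)=\{p\}$, and let $\mathfrak p$ be the prime of $k$ above $p$. Then
\[
\widehat\deg\,\Zed(T)=\frac{h(k)}{|o_k^\times|}\ \Int_p(T)\,\log N(\mathfrak p)\prod_{\ell\ne p}N_{L_\ell}(T).
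\]
\end{proposition}
\begin{proof}
Both sides vanish unless $T$ is integral, so assume that it is. By Lemma \ref{support} we may work over $\breve O$. The stack $\M_0$ is proper and \'etale over $o_k$ \cite[\S2.1]{Ho1}. Over $\breve O$ it consists of $h(k)$ objects $E$, each with automorphism group $o_k^\times$. So the weighted Euler characteristic is $|o_k^\times|^{-1}$ times the sum of those of the fibres $\Zed(T)_E\to\M_E$.

Fix $E$, take $Y=E[p^\infty]$, and polarize $E^n$ by $T$. Then $\V=V_T\otimes\Q_p$, with standard basis $\bx$. Let $\mathfrak L\subset V_T\otimes\A_f^p$ be a lattice that contains $\bx$ and is isometric to $\prod_{\ell\ne p}L_\ell$. It defines a polarized quotient of $E^n$ by a subgroup of order prime to $p$. Modifying the $p$-divisible group of this quotient, as in \cite[Chapter 6]{RZ}, attaches a polarized abelian scheme to each point of $\N^{\rm nv}$. By the Serre-Tate theorem, this identifies the complete local rings of $\N^{\rm nv}$ and $\M_E^{\rm nv}$ at points where the polarization has the required degree. The generic conditions defining $\N$ and $\M_E$ correspond, and schematic closure commutes with completion. We thus obtain a morphism
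\[
\Theta_{\mathfrak L}\colon\N\to\M_E
\]
that induces isomorphisms on complete local rings at $\F$-points.

A point of $\Zed(T)_E$ gives an isogeny $E^n\to A$. Splitting its kernel into its $p$-part and its prime-to-$p$ part shows that the $\Theta_{\mathfrak L}$ induce an isomorphism
\[
\coprod_{\mathfrak L}Z(x_1)\cap\dots\cap Z(x_n)\ \simeq\ \Zed(T)_E.
\]
By Serre-Tate again, $Z(x_i)$ corresponds to the branch of $\Zed(t_i)$ defined by $x_i$. So the two derived tensor products have the same homology sheaves, and each $\mathfrak L$ contributes $\Int_p(T)$. The number of lattices $\mathfrak L$ is $\prod_{\ell\ne p}N_{L_\ell}(T)$.
\end{proof}

\subsection{Fourier coefficients of the Eisenstein series}\label{EisSec}

For a non-split prime $p$ with ramification index $e_p$, let $c_p$ be the function of Corollary \ref{localCor}. In \eqref{section} take
\[
a_p(\Lambda')=\frac{\kappa(L_p)\log p}{e_p\,\kappa(\Lambda')}\ c_p(\Lambda').
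\]
By the theorem of Li and Zhang quoted above, these constants vanish when $p\nmid2\Delta[L^\sharp:L]$. So only finitely many are non-zero. Since $e_p\log N(\mathfrak p)=2\log p$, equations \eqref{count} and \eqref{localEqn} become
\begin{equation}\label{final}
\frac{W_T(0,\Phi_\ell^*)}{\kappa(L_\ell)}=N_{L_\ell}(T)\quad\text{for all }\ell,\qquad
\frac{2\,W_T'(0,\Phi_p^*)}{\kappa(L_p)}=\Int_p(T)\log N(\mathfrak p)\quad\text{for }p\in\Diff(T,L).
\end{equation}

Let $\chi$ be the quadratic character of $k$, and choose a unitary Hecke character $\eta$ of $k$ extending $\chi^n$. At infinity, take the Siegel-Weil section of the Gaussian on the positive definite Hermitian space of dimension $n$. Let $\mathbf E(z,s)$ be the Siegel Eisenstein series of $\Phi_\infty\otimes\bigotimes_\ell\Phi_\ell^*$, written as a function of weight $n$ on the Hermitian upper half-space. For $T>0$ and any sufficiently large finite set $\Sigma$ of primes, one has \cite[\S\S8--9]{KR3}
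\begin{equation}\label{product}
\mathbf E_T(z,s)=W_{T,\infty}(z,s)\ b^\Sigma(s)^{-1}\prod_{\ell\in\Sigma}W_T(s,\Phi_\ell^*),\qquad b^\Sigma(s)=\prod_{i=1}^nL^\Sigma(s+i,\chi^i).
\end{equation}
Moreover $W_{T,\infty}(z,0)=\kappa_\infty q^T$, where $\kappa_\infty\ne0$ is independent of $T$ and $z$. The value $b^\Sigma(0)$ is finite and non-zero. We define
\[
\mathcal E(z,s)=C_L^{-1}\,\mathbf E(z,s),\qquad C_L=\kappa_\infty\,b^\Sigma(0)^{-1}\prod_{\ell\in\Sigma}\kappa(L_\ell).
\]
The constant $C_L$ is independent of the large set $\Sigma$, because $\kappa(L_\ell)=\prod_{i=1}^n(1-\chi(\ell)^i\ell^{-i})$ for almost all $\ell$. The following statement completes the proof of the Main Theorem.

\begin{corollary}
For every positive definite $T\in\Herm_n(k)$,
\[
\widehat\deg\,\Zed(T)\ q^T=\frac{2\,h(k)}{|o_k^\times|}\ \mathcal E_T'(z,0).
\]
\end{corollary}
\begin{proof}
Each prime of $\Diff(T,L)$ contributes a factor to \eqref{product} that vanishes at $s=0$. If there is more than one such prime, the right side is zero, and the left side is zero by Lemma \ref{support}. Otherwise $\Diff(T,L)=\{p\}$. Then \eqref{product} and \eqref{final} give
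\[
\mathcal E_T'(z,0)=\frac12\,\Int_p(T)\log N(\mathfrak p)\prod_{\ell\ne p}N_{L_\ell}(T)\cdot q^T,
\]
and the result follows from Proposition \ref{globalGeom}.
\end{proof}

\begin{remark}
If $T$ is non-singular but not positive definite, then $W_{T,\infty}(z,0)=0$. The correction terms carry a factor $s$, so they do not affect $\mathcal E_T'(z,0)$. The archimedean interpretation of these coefficients, due to Liu \cite{Li} and Garcia and Sankaran \cite{GS}, is therefore unchanged.
\end{remark}

\end{document}
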